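# The $\bar\partial$-approach to scattering for large solutions of the KP-II equation

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every solution of the KP-II equation on $\mathbb R^2$ with real initial data in $L^1\cap L^2$ scatters. As $t\to\pm\infty$ it approaches, in $L^2$, a solution of the linearized equation, and this linear solution is the same for both signs. The data need not be small or smooth, and need not have zero mass. We also show that the solution depends continuously on its data, uniformly for all times. The proofs use the $\bar\partial$-equation for the Faddeev-type eigenfunctions of the heat operator.

## 1. Introduction

Consider the Kadomtsev–Petviashvili II equation
$$(u_t+u_{xxx}-6uu_x)_x+3u_{yy}=0,\quad z=(x,y)\in\mathbb R^2,\quad u|_{t=0}=u_0,\tag{1.1}$$
where
$$u_0\ \text{is real},\qquad u_0\in L^1(\mathbb R^2)\cap L^2(\mathbb R^2).\tag{1.2}$$
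By the solution of (1.1) we mean the one given by the following theorem of Bourgain ([Bo], see also [IM]).

**(B)** For real $u_0\in L^2$ there is a global solution $u\in C(\mathbb R;L^2)$, with $\|u(t)\|_2=\|u_0\|_2$. The map $u_0\mapsto u$ is continuous from $L^2$ to $C([-t_0,t_0];L^2)$ for each $t_0$. If $u_0\in H^3$, then $u\in C(\mathbb R;H^3)$.

The linearized equation is solved by the unitary group
$$S(t)v=\int e^{i(pz+\omega(p)t)}\hat v(p)\,dp,\qquad \hat v(p)=\frac1{(2\pi)^2}\int e^{-ipz}v(z)\,dz,\tag{1.3}$$
where $p=(\xi,\eta)$ and $\omega(p)=\xi^3-3\eta^2/\xi$. We study the following question.

**Problem 1.** Let $u_0$ be localized but arbitrarily large. Do there exist $u_\pm$ such that $\|u(t)-S(t)u_\pm\|_2\to0$ as $t\to\pm\infty$?

A positive answer has long been expected, because KP-II has no localized solitary waves; see [KS] for a discussion. Formal perturbation theory also suggests that $u_+=u_-$, see [ZS].

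For small data much is known. In [HHK] scattering was proved when $\||\xi|^{-1/2}\hat u_0\|_2$ is small. Large time asymptotics of small, regular, localized solutions were obtained in [Ki], [HN], [Wu]. The $\bar\partial$-scheme for (1.1) was found in [ABF] and justified for small data in [W].

For large data, [dBM] excludes $L^2$-compact solutions travelling to the right, and [MMPP] gives decay along sequences of times in certain growing regions. It was observed in [GN] that inverse $\bar\partial$-problems of the present type are solvable without smallness. In [G] it was shown that the direct transform has no singularities for real exponentially decaying potentials. To our knowledge, Problem 1 has remained open, even for $u_0\in C_0^\infty$.

In this work we solve Problem 1 for all $u_0$ satisfying (1.2), and we show that $u_+=u_-$. We also prove stability uniformly in time. See Theorems 1 and 2 of Section 6. The class (1.2) includes data such as Gaussians, for which the norm of [HHK] is infinite. We obtain no rate of convergence, and we do not treat large data in the space of [HHK] which fail (1.2).

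The argument has three steps.

1. From $u_0$ we find bounded scattering data $F$ with $\|F\|_2\le\|\hat u_0\|_2$.
2. From $F$ we find $u(t)$ by means of integral equation (3.2), and we show that $\|F\|_2=\|\hat u_0\|_2$.
3. We solve (3.2) in the Wiener algebra of the variables $(x,y,t)$. This shows that the Fourier transform of $S(-t)u(t)$ tends weakly to $F$. Equality of the norms makes the convergence strong.

Our method resembles the form of the $\bar\partial$-approach used by Novikov [No] for the Schrödinger equation at fixed energy. There the Faddeev amplitude is written in momentum space, and a complex coordinate turns its $\bar\partial$-equation into a Cauchy–Green integral equation. That equation is estimated through the modulus of its data, stably enough to allow truncation. Such estimates suit Problem 1, because the flow changes only the phase of $F$.

In [No] large potentials are handled by taking the energy high. Here there is no such parameter. We use instead Vekua's similarity principle [V] (as in [GN]), Sturm's theorem on zeros [A], a logarithmic estimate in the manner of [BG], and Wiener's lemma. Wiener-type lemmas were used for linear dispersive estimates in [BeG]. The closest result for another equation is the large data scattering theorem for the defocusing Davey–Stewartson II equation in [NRT] (see also [P]), which also rests on a nonlinear Plancherel identity.

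Section 2 fixes notation. Sections 3, 4, 5 develop the method, and Section 6 collects the results. The lemmas are proved in Sections 7, 8, 9, 10.

## 2. Scattering data and the coordinate $k$

We write $k=a+ib$ and $\bar\partial=\partial/\partial\bar k$. The Riemann sphere is $\hat{\mathbb C}$, and $dk$ is Lebesgue measure on $\mathbb C$. Let
$$D=\partial_y-\partial_x^2,\qquad P_k(p)=i\eta+\xi^2+2k\xi,\tag{2.1}$$
so that $P_k$ is the symbol of $D-2ik\partial_x$. We put $1/P_\infty=0$ and
$$\|F\|_*=\sup_{k\in\mathbb C,\ q\in\mathbb R^2}\int\frac{|F(p-q)|}{|P_k(p)|}\,dp.$$

**Lemma 1.** *There is an absolute constant $c$ such that, for $\delta>0$ and $F\in L^2\cap L^\infty$,*
$$\int_{|P_k|>\delta}|P_k|^{-2}dp\le c\,\delta^{-1/2},\qquad \|F\|_*\le c\,\|F\|_\infty^{1/3}\|F\|_2^{2/3}.\tag{2.2}$$
*The map $k\mapsto F(\cdot-q)/P_k$ is continuous from $\hat{\mathbb C}$ to $L^1$, uniformly in $q$.*

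The proof is in Section 7.

Let $W_d$ be the algebra of functions $\int e^{ip\cdot}m(p)\,dp$ with $m\in L^1(\mathbb R^d)$, normed by $\|m\|_1$. Its elements are continuous and vanish at infinity.

Let $\mathcal N$ be the set of real $u$ with $\hat u\in C_0^\infty(\{\xi\ne0\})$. Fix real even functions $\chi\in C_0^\infty(\mathbb R^2)$ and $\chi_1\in C_0^\infty(\mathbb R)$, equal to $1$ near $0$, with $\chi$ radial and nonincreasing. Define
$$\widehat{J_nu}(p)=\chi(p/n)\,(1-\chi_1(n\xi))\,\widehat{\chi(\cdot/n)u}\,(p).\tag{2.3}$$
The operators $J_n$ send the class (1.2) into $\mathcal N$. They are uniformly bounded on $L^1$ and on $L^2$, and they tend strongly to $I$ on $L^2$.

For $u$ as in (1.2) consider the Faddeev-type equation
$$\mu+K_k\mu=1,\quad \mu(\cdot,k)\in1+W_2,\tag{2.4}$$
where
$$K_kf=G_k(uf),\qquad G_kf=\int\frac{e^{ipz}\hat f(p)}{P_k(p)}\,dp.$$
Its solutions satisfy $(D-2ik\partial_x+u)\mu=0$. By Lemma 1,
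$$\|K_k\|_{W_2\to W_2}\le\|\hat u\|_*,\qquad \|K_k\|_{L^\infty\to W_2}\le c\,\|u\|_1^{1/3}\|u\|_2^{2/3}.\tag{2.5}$$
Lemma 1 also shows that $K_k$, as an operator on $W_2$, and $K_k1\in W_2$ are jointly norm continuous in $k\in\hat{\mathbb C}$ and $u\in L^2$, as long as $u$ stays bounded in $L^1$.

The operator $K_k$ is compact on $W_2$. Indeed, it acts as $m\mapsto(\hat u*m)/P_k$. For $u\in\mathcal N$ and $\|m\|_1\le1$ the functions $\hat u*m$ are bounded in $C^1\cap L^1$, while $1/P_k$ is locally integrable and tends to $0$ at infinity. The general case follows by approximation with (2.3).

On $\{\xi\neq0\}$ we use the coordinate $k$, $a\ne0$, given by $p(k)=(-2a,4ab)$. Then
$$dp=8|a|\,dk,\qquad P_k(p(k'))=4a'(k'-k),\qquad p(-\bar k)=-p(k),\tag{2.6}$$
$$P_k(p(k)+q)=P_{-\bar k}(q)=\overline{P_k(-q)}.\tag{2.7}$$
We call $u$ *nonsingular* if $I+K_k$ is invertible on $W_2$ for all $k$. The scattering data of such a $u$ are
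$$F(p(k))=\widehat{u\mu(\cdot,k)}\,(p(k)).\tag{2.8}$$

## 3. The $\bar\partial$-equation with data of arbitrary size

Let $\mathcal X$ be the set of $F\in L^2\cap L^\infty$ with $F(-p)=\overline{F(p)}$. For $F\in\mathcal X$ and $(z,t)\in\mathbb R^3$ put
$$\sigma(k)=2\pi\,\mathrm{sgn}(a)\,F(p(k)),$$
$$\varphi(k)=p(k)z+\omega(p(k))t=-2ax+4aby-8t\,\mathrm{Re}\,k^3,$$
$$\mathcal C\rho(k)=\frac1\pi\int\frac{\rho(k')}{k-k'}\,dk',\qquad Tf=\mathcal C(\sigma e^{i\varphi}\bar f).$$
By (2.6), under the substitution $p=p(k')$,
$$\frac{\sigma(k')\,dk'}{\pi(k-k')}=-\frac{F(p)\,dp}{P_k(p)}.\tag{3.1}$$
So, by Lemma 1, if $|\rho|\le C|\sigma|$, then $\mathcal C\rho$ is continuous on $\hat{\mathbb C}$ and vanishes at $\infty$.

Consider in $C(\hat{\mathbb C})$ the equation
$$\mu=1+T\mu.\tag{3.2}$$
By Liouville's theorem it is equivalent to
$$\bar\partial\mu=\sigma e^{i\varphi}\bar\mu,\qquad \mu(\infty)=1.\tag{3.3}$$

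**Lemma 2.** *Let $F\in\mathcal X$. For each $(z,t)$ the real-linear operator $I-T$ is invertible on $C(\hat{\mathbb C})$, and its inverse has norm at most $1+\|F\|_*e^{2\|F\|_*}$. The solution $\mu_F(z,t,k)$ of (3.2) has no zeros, and*
$$\big|\log|\mu_F(z,t,k)|\big|\le\int\frac{|F|}{|P_k|}\,dp,\qquad \mu_F(z,t,-\bar k)=\overline{\mu_F(z,t,k)}.\tag{3.4}$$
*If $F_n\in\mathcal X$ and $\|F_n-F\|_*\to0$, then $\mu_{F_n}\to\mu_F$ uniformly in $z,t,k$.*

**Lemma 3.** *Let $F\in\mathcal X$. Then*
$$\mu_F(z,t,0)=1-\int\frac{e^{i(pz+\omega(p)t)}F(p)}{P_0(p)}\,dp+r_F(z,t),\qquad r_F\in W_3,\tag{3.5}$$
*and $\mu_F(z,t,0)\to1$ as $|z|+|t|\to\infty$. If $F_n\in\mathcal X$ and $\|F_n-F\|_*\to0$, then $r_{F_n}\to r_F$ in $W_3$.*

These lemmas are proved in Sections 7 and 8.

## 4. Finding $F$ from $u_0$

The four lemmas of this section are proved in Section 9.

**Lemma 4.** *Let $u\in\mathcal N$ be nonsingular, and let $\mu$, $F$ be given by (2.4), (2.8). Then $F\in\mathcal X$, $\mu(z,k)=\mu_F(z,0,k)$ and $\|F\|_2=\|\hat u\|_2$.*

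**Lemma 5.** *Let $\mathcal U$ be a set of real functions, compact in $L^2$ and bounded in $L^1$. Then $I+K_k$ is invertible for $u\in\mathcal U$ and $a=0$. Moreover, there are a constant $C$ and a bounded function $\varepsilon(k)$, tending to $0$ as $k\to\infty$, such that the data of every nonsingular $u\in\mathcal U\cap\mathcal N$ satisfy*
$$\|F\|_\infty\le C,\qquad \sup_z|\mu_F(z,0,k)-1|\le\varepsilon(k).\tag{4.1}$$

**Lemma 6.** *Let $u\in\mathcal N$ and $a\ne0$. Then no solution of (2.4) has a zero in $\mathbb R^2$.*

**Proposition 1.** *Every $u\in\mathcal N$ is nonsingular.*

*Proof.* The set of $\tau\in[0,1]$ for which $\tau u$ is nonsingular is open and contains $0$. We show that it is closed. Let $\tau_j$ belong to it and tend to $\tau$. By Lemma 5 it suffices to consider a fixed $k$ with $a\ne0$.

By Lemmas 4 and 5 the solutions $\mu_j$ for $\tau_ju$ are uniformly bounded. By (2.5), $\mu_j-1$ is then bounded in $W_2$. Since $K_k$ is compact, a subsequence converges to a solution $\mu$ of (2.4) for $\tau u$.

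If the homogeneous equation had a solution $f\ne0$, then $\mu+cf$ would solve (2.4) and would have a zero for suitable $c\in\mathbb C$. Lemma 6 forbids this. The Fredholm alternative completes the proof. ∎

For general data we use a weaker notion. We say that $F\in\mathcal X$ is *attached* to a real $u_0\in L^2$ if
$$\|F\|_2\le\|\hat u_0\|_2,\qquad (D+u_0)\,\mu_F(\cdot,0,0)=0\ \text{ in distributions}.\tag{4.2}$$

**Lemma 7.** *Let $F_n$ be attached to $u_{0,n}$ and satisfy (4.1) with fixed $C$, $\varepsilon$. Suppose that $u_{0,n}\to u_0$ in $L^2$ and $F_n\to F$ weakly in $L^2$. Then $F$ is attached to $u_0$ and satisfies (4.1).*

**Proposition 2.** *Let $\mathcal K$ be a set of real functions, compact in $L^2$ and bounded in $L^1$. Then each $u_0\in\mathcal K$ has an attached $F$ satisfying (4.1), where $C$ and $\varepsilon$ depend only on $\mathcal K$.*

*Proof.* The set $\mathcal U=\mathcal K\cup\bigcup_nJ_n\mathcal K$ is compact in $L^2$ and bounded in $L^1$. By Proposition 1 and Lemmas 4 and 5, the scattering data of $J_nu_0$ are attached to $J_nu_0$ and satisfy (4.1). Apply Lemma 7 to a weakly convergent subsequence. ∎

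## 5. Finding $u(t)$ from $F$

**Lemma 8.** *Let $F\in\mathcal X\cap C_0^\infty(\{\xi\ne0\})$. Then there is a solution $u$ of KP-II, in the sense of (B), such that for all $t$*
$$\|\hat u(t)\|_2=\|F\|_2,\qquad (D+u(t))\,\mu_F(\cdot,t,0)=0.\tag{5.1}$$

The proof is in Section 10.

**Proposition 3.** *Let $F$ be attached to $u_0$. Then the solution $u$ of (1.1) satisfies (5.1) for all $t$.*

*Proof.* Choose uniformly bounded $F_n\in\mathcal X\cap C_0^\infty(\{\xi\neq0\})$ converging to $F$ in $L^2$. By Lemmas 1 and 2, $\mu_{F_n}\to\mu_F$ uniformly. Let $u_n$ be the solutions given by Lemma 8.

Any weak limit point $v$ of $u_n(0)$ in $L^2$ satisfies $(D+v)\mu_F(\cdot,0,0)=0$. Since $\mu_F$ has no zeros, (4.2) gives $v=u_0$. Thus $u_n(0)\to u_0$ weakly, and
$$\|\hat u_0\|_2\le\lim\|\hat u_n(0)\|_2=\|F\|_2\le\|\hat u_0\|_2.$$
So equality holds and the convergence is strong. By (B), $u_n(t)\to u(t)$ in $L^2$ for every $t$, and (5.1) passes to the limit. ∎

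**Proposition 4.** *Let $F_n$ be attached to $u_{0,n}$, and let $u_n$ be the corresponding solutions. Suppose that the $F_n$ are uniformly bounded and converge in $L^2$ to $F=\hat v$. If $|t_n|\to\infty$, then $S(-t_n)u_n(t_n)\to v$ in $L^2$.*

*Proof.* Write $F_n=\hat v_n$ and $\mu_n(t)=\mu_{F_n}(\cdot,t,0)$. Apply $D$ to (3.5) and use (5.1). This gives, in tempered distributions on $\mathbb R^2$,
$$u_n(t)-S(t)v_n=-u_n(t)\,(\mu_n(t)-1)-Dr_{F_n}(\cdot,t).\tag{5.2}$$
By Lemmas 1, 2, 3, $\|\mu_n(t_n)-1\|_\infty\to0$. So at $t=t_n$ the first term on the right tends to $0$ in $L^2$.

For the second term write $r_{F_n}=\int e^{i(pz+\lambda t)}\rho_n(p,\lambda)\,dp\,d\lambda$. By Lemma 3, $\rho_n$ converges in $L^1(\mathbb R^3)$. If $\hat h\in C_0^\infty(\{\xi\ne0\})$, then $S(t)h$ is a Schwartz function, and
$$\langle Dr_{F_n}(\cdot,t_n),S(t_n)h\rangle=(2\pi)^2\int e^{i\lambda t_n}\rho_n(p,\lambda+\omega(p))\,P_0(p)\,\overline{\hat h(p)}\,dp\,d\lambda.$$
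This tends to $0$ by the Riemann–Lebesgue lemma.

Such $h$ are dense in $L^2$. Therefore the bounded sequence $S(-t_n)u_n(t_n)$ converges weakly to $v$. By Proposition 3 its norms equal $\|v_n\|_2$, which tend to $\|v\|_2$. So it converges strongly. ∎

## 6. Scattering and stability for data in $L^1\cap L^2$

**Theorem 1.** *Let $u_0$ satisfy (1.2), and let $u$ be the solution of (1.1). Then there is a real $u_\infty\in L^2$, with $\hat u_\infty\in L^\infty$ and $\|u_\infty\|_2=\|u_0\|_2$, such that*
$$\|u(t)-S(t)u_\infty\|_2\to0\quad\text{both as }t\to+\infty\text{ and as }t\to-\infty.\tag{6.1}$$
*The function $F=\hat u_\infty$ is the only one attached to $u_0$. It determines the solution by*
$$u(z,t)=-\frac{D\mu_F(z,t,0)}{\mu_F(z,t,0)}.\tag{6.2}$$

*Proof.* An attached $F$ exists by Proposition 2. Define $u_\infty$ by $\hat u_\infty=F$. Proposition 3 gives (6.2) and the equality of norms. Proposition 4 with $F_n=F$ gives (6.1). Since (6.1) determines $u_\infty$, the attached function is unique. ∎

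**Theorem 2.** *Let $u_{0,n}$ and $u_0$ satisfy (1.2), with $\sup_n\|u_{0,n}\|_1<\infty$ and $u_{0,n}\to u_0$ in $L^2$. Then the asymptotic states converge in $L^2$, and*
$$\sup_{t\in\mathbb R}\|u_n(t)-u(t)\|_2\to0.\tag{6.3}$$

*Proof.* By Proposition 2 the attached functions $F_n$ satisfy (4.1) uniformly. By Lemma 7 and Theorem 1, their only weak limit point is $F=\hat u_\infty$. Their norms converge to $\|F\|_2$, so $F_n\to F$ in $L^2$.

To prove (6.3), it suffices to show that $\|u_n(t_n)-u(t_n)\|_2\to0$ along any subsequence on which $t_n$ is bounded or $|t_n|\to\infty$. The first case follows from (B). The second follows from Proposition 4 and (6.1). ∎

**Corollary 1.** *Under (1.2), let $\Omega_t\subset\mathbb R^2$ be any measurable sets of area $o(t^2)$. Then $\int_{\Omega_t}u(t)^2dz\to0$ as $|t|\to\infty$.*

To see this, use (6.1), approximate $u_\infty$ in $L^2$ by $h\in L^1\cap L^2$, and apply the linear estimate $\|S(t)h\|_\infty\le c|t|^{-1}\|h\|_1$ of [S].

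## 7. Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* If $|P_k|\le\delta$, then
$$|\xi(\xi+2a)|\le\delta,\qquad|\eta+2b\xi|\le\delta.\tag{7.1}$$
This set has measure at most $8\delta^{3/2}$. Dyadic summation gives the first bound of (2.2), and also $\int_{|P_k|\le\delta}|P_k|^{-1}dp\le c\delta^{1/2}$. Hence
$$\|F\|_*\le c\,(\delta^{1/2}\|F\|_\infty+\delta^{-1/4}\|F\|_2).$$
Optimizing in $\delta$ gives the second bound.

For the continuity statement we may assume, by (2.2), that $F$ has compact support. We may also replace $1/P_k$ by the bounded function $\overline{P_k}/\max(|P_k|,\delta)^2$, at the cost of a uniform error $c\delta^{1/2}\|F\|_\infty$. This function is continuous in $(k,p)$ and tends to $0$ as $p\to\infty$, locally uniformly in $k$. This proves continuity at finite $k$.

Finally, fix $M$ and use (7.1) with $\delta=M$. For fixed $\eta$, the set of $\xi$ with $|P_k|\le M$ has measure at most $4M/\max(|a|,|b|)$. So the part of $\operatorname{supp}F(\cdot-q)$ where $|P_k|\le M$ has measure tending to $0$ as $k\to\infty$, uniformly in $q$. The remaining part contributes at most $\|F\|_1/M$. This proves continuity at $\infty$. ∎

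*Proof of Lemma 2.* By (3.1), $\|T\|\le\|F\|_*$ and
$$|Tf(k)-Tf(k')|\le d(k,k')\|f\|_\infty,\qquad d(k,k')=\|F/P_k-F/P_{k'}\|_1.\tag{7.2}$$
Thus $T$ is compact, by Lemma 1 and the Arzelà–Ascoli theorem.

Let $f=g+Tf$ and $f_0=Tf$. Put $\rho=\sigma e^{i\varphi}\bar f_0/f_0$, with $\rho=0$ where $f_0=0$, and put $h=\mathcal C\rho$. Then $|h|\le\|F\|_*$. Both $f_0$ and $h$ have bounded $\bar\partial$-derivatives, so they belong to $W^{1,q}_{loc}$ for all finite $q$. Hence
$$\bar\partial(e^{-h}f_0)=e^{-h}\sigma e^{i\varphi}\bar g.$$
By Liouville's theorem, $f_0=e^h\,\mathcal C(e^{-h}\sigma e^{i\varphi}\bar g)$. This gives the stated bound on $f$. In particular $I-T$ is injective, and therefore invertible.

For $\mu_F$ take instead $\rho=\sigma e^{i\varphi}\bar\mu_F/\mu_F$. The same argument gives $\mu_F=e^{\mathcal C\rho}$. So $\mu_F$ has no zeros, and the estimate in (3.4) holds.

Since $\sigma(-\bar k)=-\overline{\sigma(k)}$ and $\varphi(-\bar k)=-\varphi(k)$, the function $\overline{\mu_F(-\bar k)}$ also solves (3.3). The symmetry follows by uniqueness. The last assertion follows from
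$$\mu_{F_n}-\mu_F=(I-T_n)^{-1}(T_n-T)\mu_F,$$
where $T_n$ is the operator for $F_n$. ∎

## 8. Proof of Lemma 3

Let $\mathcal A=\mathbb C\oplus W_3$, normed by the sum of the two norms. It is a Banach algebra of functions of $(z,t)$. Wiener's lemma states that an element of $1+W_3$ without zeros in $\mathbb R^3$ is invertible in $\mathcal A$. Put
$$\mathcal B=C(\hat{\mathbb C};\mathcal A),\qquad\mathcal B_0=C(\hat{\mathbb C};W_3).$$

*Step 1: $T^2$ maps $\mathcal B$ into $\mathcal B_0$.* Multiplication by $e^{i\varphi(k)}$ is an isometry of $W_3$, strongly continuous in $k$. So $T$, read as a Bochner integral, maps $\mathcal B_0$ into itself with norm at most $\|F\|_*$.

Now let $f\in C(\hat{\mathbb C})$ be independent of $(z,t)$. Then
$$T^2f(k)=\frac1{\pi^2}\iint\frac{\sigma(k_1)\overline{\sigma(k_2)}\,f(k_2)}{(k-k_1)(\bar k_1-\bar k_2)}\,e^{i(N(k_1)-N(k_2))\cdot(z,t)}\,dk_1dk_2,\tag{8.1}$$
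where $N(k)=(-2a,\,4ab,\,-8a^3+24ab^2)$. The density in (8.1) has $L^1$ norm at most $\|F\|_*^2\|f\|_\infty$.

The polynomial map $(k_1,k_2)\mapsto N(k_1)-N(k_2)$ has rank $3$ at $(1,0)$, and hence almost everywhere. It therefore pushes integrable densities forward to integrable densities on $\mathbb R^3$. Thus $T^2f(k)\in W_3$.

Combining the two cases, we obtain for all $f\in\mathcal B$
$$\|T^2f(k)-T^2f(k')\|_{W_3}\le d(k,k')\,\|F\|_*\,\|f\|_{\mathcal B}.\tag{8.2}$$
Note also that $T^2$ is $\mathcal A$-linear, since it contains two conjugations.

*Step 2: $I-T^2$ is invertible on $\mathcal B$.* Choose a finite continuous partition of unity $\alpha_j\ge0$ on $\hat{\mathbb C}$, and points $k_j$, such that $d(k,k_j)\|F\|_*\le1/2$ on $\operatorname{supp}\alpha_j$. Put
$$\ell_j(f)=(T^2f)(k_j),\qquad Vf=T^2f-\sum_j\alpha_j\ell_j(f).$$
By (8.2), $\|V\|\le1/2$ on $\mathcal B$. By (7.2), the same bound holds on $C(\hat{\mathbb C})$ for each fixed $(z,t)$.

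The equation $f=g+T^2f$ is equivalent to the system
$$f=(I-V)^{-1}\Big(g+\sum_jc_j\alpha_j\Big),\qquad c_i-\sum_j\Lambda_{ij}c_j=\ell_i((I-V)^{-1}g),\tag{8.3}$$
where $c_i=\ell_i(f)$ and $\Lambda_{ij}=\ell_i((I-V)^{-1}\alpha_j)\in W_3$. We have $\det(I-\Lambda)\in1+W_3$.

Suppose this determinant vanished at some $(z,t)$. Then (8.3) with $g=0$ would give, at that point, a nonzero $f\in C(\hat{\mathbb C})$ with $(I-T)(I+T)f=0$. This contradicts Lemma 2, applied to $F$ and $-F$. So by Wiener's lemma $I-\Lambda$ is invertible over $\mathcal A$, which proves the claim.

*Step 3: conclusion.* Let $f=(I-T^2)^{-1}1$. Then $f=1+f_1$ with $f_1=T^2f\in\mathcal B_0$, and
$$\mu_F=(I+T)f=1+T1+(f_1+Tf_1).$$
At $k=0$ this is (3.5), by (3.1), with $r_F=(f_1+Tf_1)(0)$.

The argument of Step 1 also shows that $|T1(0)|^2\in W_3$. So $T1(0)$, like $r_F$, vanishes at infinity in $\mathbb R^3$.

Finally, $\|T_n-T\|\le\|F_n-F\|_*$ on $\mathcal B_0$, and
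$$\|T_n^2-T^2\|\le(\|F_n\|_*+\|F\|_*)\,\|F_n-F\|_*\quad\text{on }\mathcal B.$$
These bounds give the continuity of $r_F$. ∎

## 9. Proofs of Lemmas 4, 5, 6, 7

*Proof of Lemma 4.*

*Step 1: decay of $F$.* Write $\mu-1=\int e^{ipz}m_k(p)\,dp$. Then (2.4) reads
$$m_k+(\hat u*m_k)/P_k=-\hat u/P_k.$$
By continuity on $\hat{\mathbb C}$, the inverse of the operator on the left is bounded on $L^1$ uniformly in $k$. Since $\hat u$ has compact support, conjugation by the weight $(1+\epsilon|p|)^3$ changes this operator by $O(\epsilon)$ in norm, uniformly in $k$. Taking $\epsilon$ small, we get $\sup_k\|(1+|p|)^3m_k\|_1<\infty$. Since $F(p(k))=(\hat u+\hat u*m_k)(p(k))$, it follows that
$$|F(p)|\le C(1+|p|)^{-3}.\tag{9.1}$$
By (2.7), $\mu(z,-\bar k)=\overline{\mu(z,k)}$. Thus $F\in\mathcal X$.

*Step 2: the $\bar\partial$-equation.* Let $Y$ be the space of continuous $f$ with finite norm $\sup|f(z)|/(1+|z|^2)$. Since $u$ is a Schwartz function, $K_k$ maps $Y$ boundedly into $W_2$. Hence $I+K_k$ is also invertible on $Y$. By (3.1),
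$$K_kf(z)=-2\pi\,\mathcal C\big[\mathrm{sgn}(a)\,\widehat{uf}(p(\cdot))\,e^{ip(\cdot)z}\big](k).$$

Near a point with $a\ne0$, split the density by a smooth cutoff. The near part has $C^2$ norm at most $C(1+|z|^2)\|f\|_Y$. The far part gives a holomorphic function bounded by $C\|f\|_Y$. So for $a\neq0$ the operator $K_k$ on $Y$ is $C^1$ in $k$, and
$$(\bar\partial K_k)f=-2\pi\,\mathrm{sgn}(a)\,\widehat{uf}(p(k))\,e^{ip(k)z}.$$

Differentiating (2.4) gives $(I+K_k)\bar\partial\mu=\sigma e^{ip(k)z}$. On the other hand, (2.7) and the reality of $u$ give $(I+K_k)(e^{ip(k)z}\bar\mu)=e^{ip(k)z}$. Hence the equation in (3.3) holds for $t=0$ and $a\neq0$. Since $\mu$ is continuous on $\hat{\mathbb C}$, it holds in distributions on all of $\mathbb C$, and $\mu(\infty)=1$. Thus $\mu=\mu_F$.

*Step 3: the norm of $F$.* Let $A(k)=\int u(\mu-1)\,dz$. Then $A(\infty)=0$, and Step 2 gives $\bar\partial A=2\pi\,\mathrm{sgn}(a)|\sigma|^2$. Using the symmetry of $|\sigma|$, we obtain
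$$A(k)=2\int\frac{\mathrm{sgn}(a')|\sigma(k')|^2}{k-k'}\,dk'=4\int_{a'>0}\frac{a'|\sigma(k')|^2\,dk'}{(k-k')(k+\bar k')}.$$
Let $k\to+\infty$ along the real axis. By (9.1) and (3.1), the region $|a'|>k/2$ contributes $O(k^{-3})$. In the remaining region dominated convergence applies to the second integral multiplied by $k^2$. Therefore
$$k^2A(k)\to2\int|a'||\sigma|^2dk'=\pi^2\|F\|_2^2.\tag{9.2}$$

We now compute the same limit from (2.4). Let $G_k'$ be the transpose of $G_k$. Then
$$A(k)=-\int uG_ku\,dz-\int(G_k'u)\,u\,(\mu-1)\,dz.\tag{9.3}$$
On $\operatorname{supp}\hat u$,
$$\frac1{P_k}=\frac1{2k\xi}-\frac{i\eta+\xi^2}{4k^2\xi^2}+O(k^{-3}).$$
Since $|\hat u|^2$ is even, the first term of (9.3) equals $\pi^2k^{-2}\|\hat u\|_2^2+O(k^{-3})$.

Let $U$ be the Schwartz function with $U_x=u$. In $W_2$ we have
$$G_ku=\frac{iU}{2k}+O(k^{-2}),\qquad G_k'u=-\frac{iU}{2k}+O(k^{-2}).$$
Since $\|K_k\|\to0$, also $\mu-1=-iU/(2k)+o(k^{-1})$. As $\int U^2U_x\,dz=0$, the second term of (9.3) is $o(k^{-2})$. Comparison with (9.2) gives $\|F\|_2=\|\hat u\|_2$. ∎

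*Proof of Lemma 5.* For $a=0$, $G_k$ is convolution with a forward heat kernel with drift. So the values of $G_kf$ on $\{y\le y_0\}$ depend only on the values of $f$ there.

Divide the plane into finitely many horizontal strips, two of them half-planes, on each of which $u$ is so small in $L^2$ that the second bound in (2.5) is less than $1$. A bounded solution of $f+K_kf=0$ then vanishes on each strip in turn, starting from the lowest. So $I+K_k$ is invertible.

By continuity and compactness, there is $\delta>0$ such that $(I+K_k)^{-1}$ exists and is uniformly bounded when $u\in\mathcal U$ and either $|a|\le\delta$ or $|k|\ge1/\delta$. For these $k$,
$$\sup_z|\mu-1|\le C\|K_k1\|_{W_2}.\tag{9.4}$$
The right side is bounded, and it tends to $0$ as $k\to\infty$, uniformly on $\mathcal U$. Here and in the rest of this proof the constants depend only on $\mathcal U$.

Let $u\in\mathcal U\cap\mathcal N$ be nonsingular, and put $M=\sup_{z,k}|\mu|\ge1$. By (2.8), $|F|\le CM$. So it remains to bound $M$. By Lemma 4 and (3.4),
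$$\|F\|_2\le C,\qquad\log M\le\sup_k\int\frac{|F|}{|P_k|}\,dp=\sup_k\frac1\pi\int\frac{|\sigma(k')|}{|k-k'|}\,dk'.$$
On $|a'|\le\delta$ we have $|F|\le C$ by (9.4), so this region contributes at most $C$ by (2.2). We divide the region $|a'|>\delta$ into three parts.

- Where $|k-k'|>1$, (2.6) gives $|P_k|>4\delta$. By (2.2) the contribution is at most $C$.
- Where $|k-k'|<1/M$, the bound $|\sigma|\le CM$ gives at most $C$.
- In the remaining annulus, use $\int_{|a'|>\delta}|\sigma|^2dk'\le C$ and the Cauchy–Schwarz inequality. The contribution is at most $C\sqrt{\log M}$.

Hence $\log M\le C+C\sqrt{\log M}$, and $M\le C$. ∎

*Proof of Lemma 6.* We use Sturm's theorem in the following form, see [A]. Let $\theta$ be a real smooth solution of $\theta_y=\theta_{XX}+\beta\theta_X+\gamma\theta$, with smooth real coefficients, near a closed rectangle. Suppose $\theta$ has no zeros on the two vertical sides. Then the number of zeros of $\theta(\cdot,y)$ is finite and nonincreasing in $y$. It drops strictly across any $y$ at which $\theta(\cdot,y)$ has a multiple zero.

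Let $\mu$ solve (2.4). It is smooth by parabolic regularity. Since $\xi/P_k$ is bounded outside a compact set, (2.4) gives $\mu_x\in W_2$. Thus $\mu\to1$ and $\mu_x\to0$ as $|z|\to\infty$.

Suppose $\mu(z_0)=0$. Put $E=e^{ikx-k^2y}$, and choose a real $\alpha$ such that $\theta=\mathrm{Re}(e^{i\alpha}E\mu)$ satisfies $\theta_x(z_0)=0$. Then $\theta$ has a multiple zero at $z_0$. Since $u$ is real, $(D+u)\theta=0$. In the coordinates $X=x-2by$ and $y$, this equation has the form above, and
$$\theta/|E|=\cos(aX+\alpha)+o(1)\quad\text{as }|z|\to\infty.$$
This asymptotic formula may be differentiated once in $X$.

Take a large rectangle with $z_0$ in its interior and with $\cos(aX+\alpha)=1$ on its vertical sides. Then $\theta>0$ on these sides. On both horizontal sides $\theta$ has exactly as many zeros as the cosine. This contradicts Sturm's theorem. ∎

*Proof of Lemma 7.* Weak limits preserve membership in $\mathcal X$ under the bound $\|F_n\|_\infty\le C$, and they preserve this bound and the inequality in (4.2). Also $\sigma_n\to\sigma$ weakly-$*$ in $L^\infty$.

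Fix $z$. The functions $\mu_{F_n}(z,0,\cdot)$ and their $\bar\partial$-derivatives are uniformly bounded, so these functions are locally equicontinuous. By (4.1) they are precompact in $C(\hat{\mathbb C})$. Every limit point solves (3.3) with data $F$.

By uniqueness, $\mu_{F_n}(z,0,k)\to\mu_F(z,0,k)$ pointwise and boundedly. So the second bound of (4.1) and the equation in (4.2) pass to the limit. ∎

## 10. Proof of Lemma 8

*Step 1: the differential equations.* This is the standard dressing argument, see [ZM]. Since $\sigma$ has compact support, Lemma 2 shows that $\mu=\mu_F$ is smooth in $(z,t)$, with all derivatives bounded. Put $\kappa=ik$. For large $k$,
$$\mu=1+\sum_{j\ge1}w_j\kappa^{-j},\qquad w_j=\frac{i^j}\pi\int k^{j-1}\sigma e^{i\varphi}\bar\mu\,dk.\tag{10.1}$$
The $w_j$ are real by (3.4).

Let $E=\exp(\kappa x+\kappa^2y-4\kappa^3t)$ and $\psi=E\mu$. Since $Ee^{i\varphi}=\bar E$, we have $\bar\partial\psi=\sigma\bar\psi$. This equation is preserved by any differential operator $L$ in $(z,t)$ with real coefficients independent of $k$. So, by Lemma 2, $L\psi=0$ whenever $E^{-1}L\psi\to0$ as $k\to\infty$.

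Put $u=2w_{1,x}$ and
$$L_1=D+u,\qquad L_2=\partial_t+4\partial_x^3-6u\partial_x-3u_x-6w_{1,y}.$$
By (10.1), $E^{-1}L_1\psi=O(1/k)$. Hence $L_1\psi=0$, that is,
$$(D-2\kappa\partial_x+u)\mu=0.\tag{10.2}$$
At $k=0$ this is the equation in (5.1).

The coefficient of $\kappa^{-1}$ in (10.2) gives $2w_{2,x}=Dw_1+uw_1$. With this relation, the coefficients of $\kappa^1$ and $\kappa^0$ in $E^{-1}L_2\psi$ vanish. So $L_2\psi=0$. Direct calculation shows that $[L_2,L_1]$ is multiplication by
$$u_t+u_{xxx}-6uu_x+6w_{1,yy}.$$
Since $\psi$ has no zeros, this function vanishes. Its $x$-derivative is the left side of (1.1).

*Step 2: the norm of $u$.* Fix $t$, and write $\log\mu=\sum\nu_j\kappa^{-j}$ for large $k$. Then
$$\nu_1=w_1,\qquad\nu_2=w_2-\tfrac12w_1^2,\qquad\nu_3=w_3-w_1w_2+\tfrac13w_1^3.$$
Divide (10.2) by $\mu$. The coefficient of $\kappa^{-2}$ gives $u^2=4D\nu_2-8\nu_{3,x}$. With $\chi_R=\chi(\cdot/R)$, it follows that
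$$\int\chi_Ru^2dz=\Phi_R(\nu_2,\nu_3),\tag{10.3}$$
where
$$\Phi_R(f,g)=\int\big(8g\,\partial_x\chi_R-4f\,(\partial_y+\partial_x^2)\chi_R\big)\,dz.$$
If $f$ and $g$ are $O(|z|^{-2})$, then $\Phi_R(f,g)=O(1/R)$.

Let $g\in C_0^\infty(\{a\ne0\})$. The map $p(k)$ has nonzero Jacobian on $\operatorname{supp}g$, so $|\bar\partial\varphi|\ge c|z|$ there for large $z$. With $g_1=g/(\pm i\bar\partial\varphi)$ we get, uniformly in $k$,
$$\mathcal C(ge^{\pm i\varphi})=g_1e^{\pm i\varphi}-\mathcal C(e^{\pm i\varphi}\bar\partial g_1)=O(|z|^{-1}).\tag{10.4}$$
In particular, $T1$ and $\mu-1=(I-T)^{-1}T1$ are $O(|z|^{-1})$.

Insert $\mu=1+T1+T(\mu-1)$ into the integral in (10.1), and write accordingly $w_j=l_j+Q_j+e_j$. The term $l_j$ is a Schwartz function of $z$, and $Q_j=O(|z|^{-1})$. By Fubini's theorem and (10.4),
$$|e_j|\le\frac1\pi\int|\sigma|\,|\mu-1|\,\big|\mathcal C(\bar k^{j-1}\bar\sigma e^{-i\varphi})\big|\,dk=O(|z|^{-2}).$$
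Thus $\nu_j=Q_j+O(|z|^{-2})$ for $j=2,3$, and
$$\int\chi_Ru^2dz=\Phi_R(Q_2,Q_3)+O(1/R).\tag{10.5}$$

Now apply (10.3) to the data $\epsilon F$, with $\epsilon$ real and small, and compare the coefficients of $\epsilon^2$ given by the Neumann series. The linear term of $u$ is $2l_{1,x}$. By (2.6) it equals $S(t)v$, where $\hat v=F$. Hence
$$\int\chi_R\,(S(t)v)^2dz=\Phi_R\big(Q_2-\tfrac12l_1^2,\ Q_3-l_1l_2\big)=\Phi_R(Q_2,Q_3)+O(1/R).$$
Comparing with (10.5) and letting $R\to\infty$, we obtain $\|u(t)\|_2=\|v\|_2$.

*Step 3: identification with the solution of (B).* The function $u(t)$ is bounded in $L^2$, and $u_x$ is bounded. So $uu_x\in L^\infty(\mathbb R;L^2)$. Taking the Fourier transform of (1.1) on $\{\xi\ne0\}$, we find
$$u(t)=S(t)u(0)+6\int_0^tS(t-s)(uu_x)(s)\,ds.$$
Any solution $\tilde u$ from (B) with data in $H^3$ satisfies the same formula. Both functions, and their $x$-derivatives, are bounded on bounded time intervals. Unitarity of $S$ and integration by parts give
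$$\frac d{dt}\|u-\tilde u\|_2^2=6\int u_x\,(u-\tilde u)^2dz.$$
Therefore $\|u(t)-\tilde u(t)\|_2\le e^{C|t|}\|u(0)-\tilde u(0)\|_2$, with $C$ independent of $\tilde u$. Let $\tilde u(0)\to u(0)$ in $L^2$. The continuity in (B) shows that $u$ is the solution with data $u(0)$. ∎
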